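\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Fil}{{\rm Fil}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\dv}{{\rm div}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}

\begin{document}

\title{Regular covers of log terminal\\ surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
M.~Artin proved that rational double points in characteristic $p$
have finite covers by smooth germs. J.~Carvajal-Rojas, L.~Ma,
T.~Polstra, K.~Schwede and K.~Tucker proved the analogue in mixed
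characteristic $(0,p)$ for $p>5$.

We prove that every excellent henselian log terminal local ring of
dimension $2$ has a finite extension which is a regular local ring.
There is no restriction on the characteristic or on the residue field.
\end{abstract}

Let $R$ be an excellent henselian normal local domain of dimension $2$,
with residue field $k$ of characteristic $p\geqq0$.
A {\em regular cover} of $R$ is a regular local ring which contains $R$
and is finite over $R$.
Over the complex numbers, the log terminal surface singularities
(Definition \ref{dflt}) are the quotient singularities, so they have
regular covers. For $p>0$, they need not be quotients by finite groups.

If $k$ is separably closed, the existence of a regular cover forces the
fundamental group of the punctured spectrum to be finite.
Artin \cite{Ar} asked whether the converse holds for surface
singularities over an algebraically closed field of characteristic $p$,
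and constructed regular covers of the rational double points.
Carvajal-Rojas and Yasuda \cite{CY} showed that the fundamental group
is finite for every complete log terminal $R$ with algebraically closed
residue field, in equal and in mixed characteristic.
Thus, for log terminal singularities, Artin's question is whether a
regular cover always exists.

For surfaces over an algebraically closed field of characteristic
$p\geqq5$, Kawamata \cite{Ka} proved that a general index one cover of a
log terminal singularity is canonical, and Artin's theorem then gives a
regular cover. He also gave examples for $p=2,3$ where the index one
cover is not even log terminal.
In mixed characteristic with $p>5$, regular covers of strictly henselian
rational double points, and of BCM-regular surface singularities, are
constructed in \cite{CMPST}. The proof uses a classification of
equations, which is left open there for $p\leqq5$.
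To our knowledge, the existence of regular covers was open in
characteristics $2$ and $3$, and in mixed characteristic with $p\leqq5$
it was open even for rational double points.

We settle the problem in Theorem \ref{thmmain}:
{\em every log terminal $R$ has a regular cover}.
The residue field may be imperfect, so the theorem applies to points of
codimension $2$ on schemes of any dimension (Corollary \ref{corcodim}).
It also gives another proof of the finiteness of the fundamental group
(Corollary \ref{corpi}). We do not claim that the covers are Galois or
unramified in codimension $1$. For small $p$, they cannot always be
chosen so that $R$ is a direct summand \cite{CMPST}.

We do not classify the singularities. We work with filtrations for which
$p$, like a coordinate function, has positive weight. An identity in
characteristic $p$ then holds in mixed characteristic up to terms of
higher weight. A version of Hensel's lemma in Section \ref{sfil} removes
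these terms, except in finitely many weights.
In Section \ref{sdp}, we use it to cover five types of double points.
Section \ref{ssl} shows that certain trinomial equations with a variable
unit coefficient have slices of these types.
In Section \ref{scl}, we construct such an equation from the divisor
classes of $R$, and we conclude in Section \ref{smain}.

Several ingredients have precedents. Successive approximation by weight
is Arnold's method \cite{Arn}, and normal forms over regular local rings
are found by successive approximation in \cite{Li1} and \cite{CMPST}.
Inseparable covers of rational double points in equal characteristic are
studied in \cite{Ar} and \cite{Ma}. The curve in Lemma \ref{lmE} is a
Koll\'ar component, obtained by the usual tie-breaking (cf.\ \cite{Xu}).
The ring in Proposition \ref{prT} is a form of the universal abelian cover
\cite{Ne}, \cite{Ok} or Cox ring \cite{ABHW}. The twist by a variable unit
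plays the role of Kawamata's choice of a general index one cover.

\section{Weighted filtrations}\label{sfil}

This section contains the approximation lemma on which the
constructions rest. In Sections \ref{sfil} to \ref{ssl}, all local rings
are complete and noetherian, and $p\geqq0$ is the residue characteristic.

\begin{df}
{\rm 1.}
A {\em cover} of a local ring $A$ of dimension $2$ is a finite local
morphism $A\to B$ to a local ring of dimension $2$.
It is {\em regular} if $B$ is regular.

{\rm 2.}
An {\em enlargement} of a regular local ring $P$ is a ring obtained by
finitely many extensions of the form $P\to P[U]/(\varphi)$, where
$\varphi$ is monic and is irreducible over the residue field.
\end{df}

A composition of covers is a cover, and a cover of a domain is injective.
A local morphism $A\to B$ is finite if $B/\m_AB$ has finite dimension over
$A/\m_A$. An enlargement of $P$ is regular, local and finite over $P$,
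and has the same regular system of parameters. Every finite extension of
the residue field is realized by an enlargement.

Let $P$ be a regular local ring. Let $t_1,\ldots,t_r$ be a part of a
regular system of parameters, with positive integral weights $\wt(t_i)$.
Let $\Fil^e\subset P$ be the ideal generated by the monomials in the $t_i$
of weight $\geqq e$. We have
$$\gr\,P=(P/(t_1,\ldots,t_r))[t_1,\ldots,t_r].$$
This reduces to the case where all the weights are $1$ by adjoining a
$\wt(t_i)$-th root of each $t_i$.
If $f\in\Fil^d$ has a non-zero class in $\gr^dP$, we call this class the
{\em leading form} of $f$.

Until the end of Section \ref{sdp}, the $t_i$ form a full regular system
of parameters. In this case, elements $t'_i\in\Fil^{\wt(t_i)}$ whose classes
generate the algebra $\gr\,P$ form a regular system of parameters
defining the same filtration.

\begin{lm}\label{lmH}
Let $\fa\subset P$ be an ideal generated by monomials and let $d<e$ be
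integers. Let $h_i\in\Fil^{d_i}$ and $q_i\in\Fil^{d-d_i}$ be finitely many
elements. Assume that the quotient of $\gr\,P$ by the classes of the $h_i$,
the classes of the $q_i$ and the monomials in $\fa$ vanishes in weights
$\geqq e$. Then, for every $g\in\Fil^e$, there exist
$$h'_i\in h_i+\Fil^{d_i+e-d},\qquad q'_i\in q_i+\Fil^{e-d_i},\qquad
a\in\fa\cap\Fil^e$$
such that $\sum h_iq_i+g=\sum h'_iq'_i+a$.
\end{lm}

\begin{proof}
Suppose that $g\in\Fil^n$ with $n\geqq e$. By the assumption, we have
$$g\equiv\sum(\alpha_ih_i+\beta_iq_i)+a_n\mod\Fil^{n+1}$$
with $\alpha_i\in\Fil^{n-d_i}$, $\beta_i\in\Fil^{n-d+d_i}$ and
$a_n\in\fa\cap\Fil^n$. Since $\alpha_i\beta_i\in\Fil^{2n-d}\subset\Fil^{n+1}$,
we obtain
$$\sum h_iq_i+g=\sum(h_i+\beta_i)(q_i+\alpha_i)+a_n+g',\qquad
g'\in\Fil^{n+1}.$$
The classes of $h_i$ and $q_i$ are unchanged, so we can repeat this step.
The process converges since $P$ is complete and $\fa$ is closed.
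\end{proof}

\begin{cor}\label{corsub}
Let $S$ be a regular local ring with residue field $k$ and weighted
parameters $x_1,x_2,x_3$. Let $f_0\in\ZZ[x_1,x_2,x_3]$ be homogeneous of
weight $d>\max\wt(x_i)$, and let $f\in f_0+\Fil^e$ with $e>d$.
Give positive weights to variables $u,v$ and let $X_i\in\ZZ[u,v]$ be
homogeneous of weight $\wt(x_i)$. Assume the following conditions:

{\rm (1)} $f_0(X_1,X_2,X_3)$ lies in $\Fil^e$ of $S[[u,v]]$.

{\rm (2)} The quotient of $k[u,v]$ by the three polynomials
$(\partial f_0/\partial x_i)(X_1,X_2,X_3)$ vanishes in weights $\geqq e$.

\noindent
Then $S/(f)$ has a regular cover.
\end{cor}

\begin{proof}
Set $P=S[[u,v]]$ and $h_i=x_i-X_i$. By Taylor expansion, we have
$f_0(x)-f_0(X)=\sum h_iq_i$, where $q_i$ is homogeneous and is congruent to
$(\partial f_0/\partial x_i)(X)$ modulo $(h_1,h_2,h_3)$.
Lemma \ref{lmH} for $\fa=0$ and $g=f-f_0(x)+f_0(X)$ gives $f=\sum h'_iq'_i$.
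The elements $h'_1,h'_2,h'_3,u,v$ form a regular system of parameters of $P$.
Hence $B=P/(h'_1,h'_2,h'_3)$ is an $S/(f)$-algebra which is regular of
dimension $2$. Modulo $\m_S$, the element $h'_i$ equals $-X_i$ up to higher
weight. By (2), the $X_i$ generate an ideal of finite colength in $k[u,v]$.
Thus $B$ is finite over $S$.
\end{proof}

\section{Covers of double points}\label{sdp}

We construct regular covers of five types of hypersurfaces by reducing
each type to the preceding ones. Let $S$ be a regular local ring of
dimension $3$ with maximal ideal $\m$ and residue field $k$.

\begin{df}\label{dftype}
We say that $f\in\m^2$ is of one of the following types if the
corresponding condition holds for some regular system of parameters $x,y,z$.
Factorizations are taken over an algebraic closure of $k$, and
$\alpha,\beta,\gamma$ denote elements of $k^\times$.

$(A)$ The quadratic form $f\bmod\m^3$ is not a square.

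$(D)$ We have $f\equiv\ep z^2\bmod\m^3$ for a unit $\ep$, and the cubic form
$f\bmod((z)+\m^4)$ in $x,y$ is non-zero and has a simple linear factor.

$(E_6)$ For the weights $(4,3,6)$ of $(x,y,z)$, the leading form is
$\alpha x^3+G(z,y^2)$, where $G$ is a quadratic form with two distinct linear
factors and $G(1,0)\neq0$.

$(E_7)$ For the weights $(6,4,9)$, the leading form is
$\alpha z^2+\beta x^3+\gamma xy^3$.

$(E_8)$ For the weights $(10,6,15)$, the leading form is
$\alpha z^2+\beta x^3+\gamma y^5$.
\end{df}

The types $A$ and $D$ include non-isolated singularities.
In looking for a regular cover of $S/(f)$, we may multiply $f$ by a unit
and replace $S$ by an enlargement. In particular, by rescaling the
parameters, we may give $\alpha,\beta,\gamma$ any non-zero values.

\begin{pr}\label{prA}
If $f$ is of type $A$, then $S/(f)$ has a regular cover.
\end{pr}

\begin{proof}
The polar form of the quadratic form has rank $\geqq2$. After an enlargement,
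we may therefore assume $f\equiv xy+\gamma z^2\bmod\m^3$ with $\gamma\in S$.
By Lemma \ref{lmH} for $h=x$, $q=y$ and $\fa=(z^2)$, we may assume
$f=xy+\ep z^n$ with $\ep\in S$ and $n=2$.
If $\ep=ax+by+cz$ is not a unit, we have
$$f=(x+bz^n)(y+az^n)+(c-abz^{n-1})z^{n+1}.$$
Repeating this, we either reach a unit $\ep$ or obtain $f=xy$ in the limit.
In the first case, $S[[u,v]]/(x-u^n,\,y+\ep v^n,\,z-uv)$ is a regular cover.
In the second case, $S/(x)$ is one.
\end{proof}

Given parameters $x,y,z$, we call $a\in S$ a {\em $y$-term} if it is $0$ or
the product of a unit with $y^n$ for some $n\geqq0$. We write $n(a)=n$, and
$n(0)=\infty$. Since $S/(x,z)$ is a discrete valuation ring, every element
of $S$ is congruent to a $y$-term modulo $(x,z)$.

\begin{lm}\label{lmD}
Let $f$ be of type $D$. After an enlargement, there exist parameters $x,y,z$
such that
\begin{equation}
f=\ep z^2+\ep'yx^2+axz+bx+cz,\label{eqD}
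\end{equation}
where $\ep,\ep'$ are units and $a\in(y)$ and $b,c\in(y^2)$ are $y$-terms.
\end{lm}

\begin{proof}
After an enlargement and a linear change of $x,y$, the cubic form in
Definition \ref{dftype} is $xy(x+\kappa y)$. Adding a multiple of $z$ to $y$
removes the term $x^2z$. Then $f\equiv\ep z^2+yq\bmod\m^4$, where $\ep$ is a
unit and $q$ is a quadratic form congruent to $x^2+\kappa xy$ modulo $z$.
The ring $k[x,y,z]/(y,q,z^2)$ vanishes in degrees $\geqq3$.
By Lemma \ref{lmH} for $h=y$, $\fa=(z^2)$ and $(d,e)=(3,4)$, we may assume
\begin{equation}
f=\ep z^2+yq,\quad \ep\in S^\times,\quad q\in\m^2,\quad
q\equiv({\rm unit})\cdot x^2\bmod(y,z),\label{eqD1}
\end{equation}
and that the order $n$ of $f$ in $S/(x,z)$ is at least $4$.
Expanding $q$ repeatedly modulo $(x,z)$, we obtain
$$f=\ep z^2+\ep'yx^2+axz+bx+cz+r,$$
with coefficients as in the statement and a $y$-term $r$ with $n(r)=n$.

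Suppose $r\neq0$. If $n$ is even, set $j=\max(n/2,\,n-n(c))$ and
$$\varphi(U)=y^{-n}(\ep y^{2j}U^2+cy^jU+r).$$
If $n$ is odd, set $j=\max((n-1)/2,\,n-n(b))$ and
$$\varphi(U)=y^{-n}(\ep'y^{2j+1}U^2+by^jU+r).$$
In both cases, we have $j\geqq2$ and $\varphi\in S[U]$, and the reduction
$\bar\varphi\in k[U]$ is not constant.
For $\lambda\in S$, replace the parameter $z$ by $z-\lambda y^j$ if $n$ is even,
and $x$ by $x-\lambda y^j$ if $n$ is odd. This preserves (\ref{eqD1}), and
$f\equiv y^n\varphi(\lambda)$ modulo the new ideal $(x,z)$.

If $\bar\varphi$ has no root in $k$, it is irreducible of degree $2$.
Then $S[U]/(\varphi)$ is an enlargement, and taking $\lambda=U$ gives
$f\in(x,z)$. Otherwise, we take for $\lambda$ a lifting of a root, and $n$
increases. If the latter case occurs indefinitely, the parameters converge
in $S$ since $j\geqq(n-1)/2$. In the limit, we have (\ref{eqD1}) and
$f\in(x,z)$. Thus we obtain $r=0$ in all cases.
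\end{proof}

\begin{pr}\label{prD}
If $f$ is of type $D$, then $S/(f)$ has a regular cover.
\end{pr}

\begin{proof}
We may assume (\ref{eqD}). Write $2=g_0+xg_1+zg_2$ in $S$ with a $y$-term $g_0$.
In $S[[v]]$, set $\xi=z-vx$. Substituting $z=\xi+vx$, and using this expression
for $2$ in the term $2\ep vx\xi$, we obtain
\begin{equation}
f=\ep_1\xi^2+hx^2+(a+\ep g_0v)x\xi+(b+cv)x+c\xi,\label{eqD2}
\end{equation}
where
$$\ep_1=\ep(1+g_2vx),\qquad h=\ep'y+av+\ep v\bigl(v+(g_1+g_2v)\xi\bigr).$$
Set
$$\alpha=\min(2n(a),\,2n(g_0)+1),\quad\beta=\min(2n(b),\,2n(c)+1),\quad
s=\min(\alpha,\lfloor\beta/2\rfloor).$$
We have $1\leqq s\leqq n(c)$. If $s=\infty$, then $f\in(\xi,h)$ and
$S[[v]]/(\xi,h)$ is a regular cover.

Assume $s<\infty$. The ring $T=S[[u,v]]/(\xi-v^su,\,h)$ is regular with parameters
$x,u,v$. Since $a\in(y)$, the equation $h=0$ shows that $y$ is a unit times $v^2$
in $T$. The two summands of $a+\ep g_0v$ have exponents of different parity in
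$v$, and so do those of $b+cv$. Hence (\ref{eqD2}) gives $f=v^{2s}f'$ with
$$f'=\ep_1u^2+\ep_2v^{\alpha-s}xu+\ep_3v^{\beta-2s}x+\ep_4v^{2n(c)-s}u.$$
Here the $\ep_i$ are units and terms with infinite exponent are omitted.
The elements $v$ and $u$ are nilpotent modulo $(\m,f')$, so $T/(f')$ is a cover
of $S/(f)$.

If $\beta=2s$, then $T/(f')$ is regular. Otherwise, we have $f'\in\m_T^2$, and
either $\alpha=s$ or $\beta=2s+1$. The quadratic part of $f'$ then involves $xu$
or $xv$ but not $x^2$. So $f'$ is of type $A$, and Proposition \ref{prA} applies.
\end{proof}

\begin{pr}\label{prE6}
If $f$ is of type $E_6$, then $S/(f)$ has a regular cover.
\end{pr}

\begin{proof}
Suppose $p\neq3$. We may assume that the leading form is $z(z+y^2)+x^3$.
The ring $k[x,y,z]/(z,z+y^2,x^3)$ has top weight $11$. By Lemma \ref{lmH} for
$\fa=(x^3)$, we may assume $f=zq+\ep x^3$, where $q$ has leading form $z+y^2$
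and $\ep\equiv1\bmod\m$. In $T=S[[u,v]]/(z-v^3,\,x-uv)$, we have $f=v^3f'$ with
$f'=q+\ep u^3$, and $T/(f')$ is a cover. For the weights $(3,2,2)$ of the
parameters $(y,u,v)$, the leading form of $f'$ is $y^2+u^3+v^3$.
A monomial of weight $\geqq7$ has degree $\geqq3$, and is divisible by $y$ if it
has degree $3$. Hence $f'$ is of type $D$, and Proposition \ref{prD} applies.

Suppose $p=3$. We may assume that the leading form is $f_0=z^2+x^3+y^4$.
We apply Corollary \ref{corsub} with $e=13$ to
$$(X_1,X_2,X_3)=(-u^4-v^2,\ u^3,\ v^3),\qquad\wt(u)=1,\quad\wt(v)=2.$$
Condition (1) holds since $f_0(X)$ is divisible by $3\in\m$.
The ring in (2) is $k[u,v]/(u^9,v^3)$, of top weight $12$.
\end{proof}

For $p=2,3$, we also use a cover built from a parametrization of the
cusp $z^2+x^3=0$. Assume that the leading form of $f$ is $z^2+x^3+y^5$
with $p\in\{2,3\}$, or $z^2+x^3+xy^3$ with $p=2$. Let $d=30$ or $18$ be its weight.
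In $P=S[[v]]$, give $v$ the weight $d/6$ and set
$$\begin{array}{llll}
\zeta=z-v^3,&h_0=x+v^2,&q_0=x^2-xv^2+v^4&\text{ if }p=2,\\
\zeta=x+v^2,&h_0=z-v^3,&q_0=z+v^3&\text{ if }p=3.
\end{array}$$
We have
\begin{equation}
z^2+x^3=\begin{cases}h_0q_0+\zeta^2+2v^3\zeta&\text{if }p=2,\\
h_0q_0+\zeta^3-3v^2x\zeta&\text{if }p=3.\end{cases}\label{eqcusp}
\end{equation}

\begin{lm}\label{lmcusp}
Let $h,q\in P$ have the same leading forms as $h_0,q_0$.
Let $g\in(y,\zeta)^p$ and $e>d$, and assume $f\equiv hq+g\bmod\Fil^e$.
Then there exist a regular local ring $T$ with parameters $u,y,v$, where
$\wt(u)=\wt(\zeta)-\wt(y)$, a morphism $P\to T$ preserving the filtrations, and
an element $f'\in T$ such that $T/(f')$ is a cover of $S/(f)$ and that
$$\zeta=uy,\qquad h\in\Fil^{\wt(h_0)+e-d},\qquad y^pf'\equiv g\bmod\Fil^e$$
hold in $T$.
\end{lm}

\begin{proof}
We use the parameters $h_0,\zeta,y,v$ of $P$ and the ideal $\fa=(y,\zeta)^p$.
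The quotient of $\gr\,P$ in Lemma \ref{lmH} is $k[v,y,\zeta]/((v^4)+\fa)$ if $p=2$
and $k[v,y,\zeta]/((v^3)+\fa)$ if $p=3$. Its monomial of highest weight is
$v^3\zeta$ and $v^2\zeta^2$ respectively, of weight $d$.
Hence $f=h'q'+g+a$ with $a\in\fa\cap\Fil^e$ and $h'-h\in\Fil^{\wt(h_0)+e-d}$.

Set $T=P[[u]]/(h',\,\zeta-uy)$. Since $h',\zeta,y,v$ are parameters defining the
filtration of $P$, the ring $T$ is regular with parameters $u,y,v$ and $P\to T$
preserves the filtrations. In $T$, we have $f=g+a=y^pf'$ for some $f'$.
By (\ref{eqcusp}), the leading form of $f'$ is congruent to $u^p$ modulo $y$.
The image of $h'$ in $P/\m P=k[[v]]$ has order $p$. Thus $v$ and $u$ are nilpotent
modulo $(\m,f')$, and $T/(f')$ is a cover.
\end{proof}

\begin{pr}\label{prE7}
If $f$ is of type $E_7$, then $S/(f)$ has a regular cover.
\end{pr}

\begin{proof}
We may assume that the leading form is $z^2+x^3+xy^3$.

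Suppose $p\neq2$. The ring $k[x,y,z]/(x,x^2+y^3,z^2)$ has top weight $17$.
By Lemma \ref{lmH} for $\fa=(z^2)$, we may assume $f=\ep z^2+xq$, where $q$ has
leading form $x^2+y^3$ and $\ep\equiv1\bmod\m$.
In $T=S[[u,v]]/(x-v^2,\,z-uv)$, we have $f=v^2f'$ with $f'=\ep u^2+q$, and
$T/(f')$ is a cover. For the weights $(4,3,6)$ of $(y,v,u)$, the leading form
of $f'$ is $y^3+u^2+v^4$. So $f'$ is of type $E_6$.

Suppose $p=2$. We apply Lemma \ref{lmcusp} to $h_0$, $q_0$, $g=\zeta^2+xy^3$ and
$e=19$. For the weights $(5,4,3)$ of $(u,y,v)$, we obtain
$f'\equiv u^2-v^2y\bmod\Fil^{11}$. A monomial of weight $\geqq11$ has degree
$\geqq3$ and is neither $v^3$ nor $v^2y$. So $f'$ is of type $D$, with simple
factor $y$.
\end{proof}

\begin{pr}\label{prE8}
If $f$ is of type $E_8$, then $S/(f)$ has a regular cover.
\end{pr}

\begin{proof}
{\it The case $p\neq2,3,5$.}
We may assume that the leading form is $f_0=z^2+x^3-1728y^5$.
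In $S[[x',y',z']]$, write $f_0(x,y,z)-f_0(x',y',z')=\sum h_iq_i$ with
$(h_i)=(x-x',y-y',z-z')$. The Jacobian ring $k[x,y,z]/(x^2,y^4,z)$ has top weight
$28$. Hence Lemma \ref{lmH} gives $f=f_0(x',y',z')+\sum h'_iq'_i$.
The quotient by the $h'_i$ is isomorphic to $S$ and has parameters $x',y',z'$.
So we may assume $f=f_0$.

Klein's icosahedral forms \cite{Kl}
\begin{align*}
K_{12}&=uv(u^{10}+11u^5v^5-v^{10}),\\
K_{20}&=-(u^{20}+v^{20})+228(u^{15}v^5-u^5v^{15})-494u^{10}v^{10}
\end{align*}
and $K_{30}\in\ZZ[u,v]$ satisfy $K_{30}^2+K_{20}^3=1728K_{12}^5$.
At a zero of $K_{12}$ with $uv\neq0$, we have $K_{20}=-5^5(uv)^{10}$.
Hence $K_{12}$ and $K_{20}$ have no non-trivial common zero over $\bar k$, and
$S[[u,v]]/(x-K_{20},\,y-K_{12},\,z-K_{30})$ is a regular cover.

\medskip
In the remaining cases, we assume that the leading form is $f_0=z^2+x^3+y^5$.
We have $p\in\m=\Fil^6$. The monomials of weights $31$ to $37$ are as follows:
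$$\begin{array}{c|c|c|c|c|c|c}
31&32&33&34&35&36&37\\\hline
xyz&x^2y^2&y^3z&xy^4&x^2z&x^3y,\ y^6,\ yz^2&xy^2z
\end{array}$$

\medskip\noindent
{\it The case $p=5$.}
We apply Corollary \ref{corsub} with $e=31$ to $(u^5,\,-u^3-v^2,\,v^5)$, where
$\wt(u)=2$ and $\wt(v)=3$. The polynomial $f_0(X)$ is divisible by $5$, and
$k[u,v]/(u^{10},v^5)$ has top weight $30$.

\medskip\noindent
{\it The case $p=3$.}
Adding a multiple of $xy$ to $z$, we may assume
$f\equiv f_0+ax^2y^2\bmod\Fil^{33}$.
If $a\in\m$, we apply Corollary \ref{corsub} with $e=33$ to
$(-u^5-v^2,\,u^3,\,v^3)$, where $\wt(u)=2$ and $\wt(v)=5$.
We have $f_0(X)\in3\,\Fil^{30}\subset\Fil^{36}$, and $k[u,v]/(u^{12},v^3)$ has
top weight $32$.

If $a$ is a unit, we apply Lemma \ref{lmcusp} with $e=33$ to
$$h=h_0+\tfrac12avy^2,\quad q=q_0-\tfrac12avy^2,\quad
g=\zeta^3+y^5+ay^2(\zeta^2-2v^2\zeta).$$
The required congruence follows from (\ref{eqcusp}), $x=\zeta-v^2$ and
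$hq\equiv h_0q_0+av^4y^2\bmod\Fil^{34}$. For the weights $(4,6,5)$ of $(u,y,v)$,
we obtain
$$f'\equiv y^2+u^3-2auv^2+au^2y\mod\Fil^{15}.$$
Thus $f'\equiv y^2\bmod\m_T^3$, and its cubic form modulo $y$ is
$u^3-2\bar auv^2+\kappa v^3$ for some $\kappa\in k$. This is not a cube in
characteristic $3$, so it has a simple linear factor. Hence $f'$ is of type $D$.

\medskip\noindent
{\it The case $p=2$.}
Here the parameters $(u,y,v)$ in Lemma \ref{lmcusp} have weights $(9,6,5)$.
Write $f\equiv f_0+axyz\bmod\Fil^{32}$.

(i) Suppose that $a$ is a unit. We have the polynomial identity
$$xyz\equiv vyq_0+y(z+vx)h_0+v^2y\zeta\mod2.$$
Hence Lemma \ref{lmcusp} applies with $e=32$ to $h=h_0+avy$, $q=q_0+ay(z+vx)$ and
$g=\zeta^2+y^5+av^2y\zeta$. We obtain
$$f'\equiv u^2+y^3+auv^2\mod\Fil^{20}.$$
Change the weights of $(u,y,v)$ to $(6,4,3)$. A monomial of old weight $\geqq20$
other than $v^4$ has new weight $>12$. So the new leading form is
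$y^3+u^2+\bar auv^2+\kappa v^4$, and $f'$ is of type $E_6$.

From now on, assume $a\in\m$. Adding a multiple of $y^2$ to $x$, we may assume
\begin{equation}
f\equiv f_0+by^3z\mod\Fil^{34}.\label{eqb}
\end{equation}

(ii) Suppose that $b$ is a unit. Lemma \ref{lmcusp} for $h_0$, $q_0$,
$g=\zeta^2+y^5+by^3(\zeta+v^3)$ and $e=34$ gives
$$f'\equiv u^2+y^3+byv^3+buy^2\mod\Fil^{22}.$$
Change the weights to $(9,6,4)$. A monomial of old weight $\geqq22$ has new
weight $>18$. So $f'$ is of type $E_7$.

Finally, assume $b\in\m$. We remove $xy^4$ by adding a multiple of $x$ to $y$,
and $x^2z$ by adding a multiple of $z$ to $x$. We then remove $yz^2$, $x^3y$ and
$y^6$ by multiplying $f$, $x$ and $y$ by units of the form $1+\lambda y$.
Thus we may write
$$f\equiv f_0+cxy^2z\mod\Fil^{38},\qquad2\equiv\mu y\mod\Fil^{10}$$
with $c,\mu\in S$.

(iii) Suppose $\mu\in\m$, so that $2\in\Fil^{10}$. We apply Corollary \ref{corsub}
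with $e=37$ to $(-u^2,\,-v^2,\,u^3+v^5)$, where $\wt(u)=5$ and $\wt(v)=3$.
We have $f_0(X)=2u^3v^5\in\Fil^{40}$, and $k[u,v]/(u^4,v^8)$ has top weight $36$.

(iv) Suppose that $\mu$ is a unit. This occurs only in mixed characteristic.
We first arrange that $c$ is a unit. Substituting $z+xy$ for $z$ adds
$x^2y^2+\mu xy^2z$ to $f$ modulo $\Fil^{38}$.
Substituting $x-y^2/3$ for $x$ then turns $x^3+x^2y^2$ into
$x^3-xy^4/3+2y^6/27$, and $2y^6\in\Fil^{42}$. Substituting $y+x/15$ for $y$
removes $-xy^4/3$. These substitutions preserve the filtration and the congruence
for $2$, and together they replace $c$ by $c+\mu$. So we may assume that $c$ is a unit.

We apply Lemma \ref{lmcusp} to $h_0$, $q_0$,
$g=\zeta^2+y^5+\mu v^3y\zeta+cxy^2z$ and $e=38$.
In $T$, we have $z=v^3+uy$ and $x\equiv-v^2\bmod\Fil^{18}$. Hence
$$f'\equiv u^2+y^3+\mu uv^3-cv^5-cuyv^2\mod\Fil^{26}.$$
Change the weights to $(15,10,6)$. A monomial of new weight $\leqq33$ has old
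weight $\leqq25$. So, for the new filtration, we have
$$f'\equiv u^2+y^3-cv^5+\mu uv^3\mod\Fil^{34}.$$
After an enlargement and a rescaling of $v$, this has the form (\ref{eqb}) with a
unit $b$. Thus (ii) applies to $f'$.

Each reduction above ends at type $D$, $E_6$ or $E_7$, and we conclude by
Propositions \ref{prD}, \ref{prE6} and \ref{prE7}.
\end{proof}

\section{Slices of twisted equations}\label{ssl}

A sum of two $p$-th powers is a $p$-th power modulo $p$, so a hypersurface with
leading form $x^a+y^b+z^c$ may fail to have the expected type.
We show that a variable unit coefficient corrects this.

Let $P$ be a regular local ring with parameters $x,y,z,w$ such that $p$ lies in
the ideal $\n=(x,y,z)$. In this section, filtrations on $P$ are defined by
weights of $x,y,z$ only.

\begin{df}
An element $F\in\n$ {\em has a good slice} if there exist an enlargement $P'$ of
$P$ and a regular system of parameters $x,y,z,t$ of $P'$ such that the image $f$
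of $F$ in $S=P'/(t)$ either lies outside $\m_S^2$ or is of one of the types in
Definition {\rm\ref{dftype}}.
\end{df}

\begin{lm}\label{lmsl}
In each of the following cases, where $\ep$ denotes a unit, $F$ has a good slice.

{\rm 1.} $p=2$ and $F\equiv x^2+(1+w)y^2\bmod(z\n+\n^3)$.

{\rm 2.} $p=3$ and $F\equiv\ep z^2+x^3+(1+w)y^3\bmod\Fil^7$ for the weights
$(2,2,3)$ of $(x,y,z)$.

{\rm 3.} $p=2$ and $F\equiv z^2+\ep x^3+(1+w)y^4\bmod\Fil^{13}$ for the weights
$(4,3,6)$.
\end{lm}

\begin{proof}
1. Write $F\equiv x^2+(1+w)y^2+z(\alpha x+\beta y+\gamma z)\bmod\n^3$.
If $\alpha$ or $\beta$ is a unit, the slice by $t=w$ is of type $A$.
Otherwise, enlarge $P$ so that $\gamma\equiv\lambda^2\bmod\m_P$, and set
$\xi=x+y+\lambda z$. Since $2\in\n$, we have $F=\xi^2+wq+C$, where $q$ and $C$ are
forms of degrees $2$ and $3$ in $\xi,y,z$ with coefficients in $P$, and
$q\equiv y^2\bmod z$.

Take $t=w-\lambda_1y-\lambda_2z$. Then $f\equiv\xi^2\bmod\m_S^3$, and the cubic form
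of $f$ modulo $\xi$ is
$$(\bar\lambda_1y+\bar\lambda_2z)\,\bar q(0,y,z)+\bar C(0,y,z).$$
The bars denote reduction of the coefficients modulo $\m_P$.
Choose $\lambda_1$ so that the coefficient of $y^3$ is $0$, and then $\lambda_2$ so
that the coefficient of $y^2z$ is $1$. Then $z$ is a simple factor and $f$ is of
type $D$.

2. Set $\xi=x+y$. Since $3\in\n$, we have $F\equiv\ep z^2+\xi^3+wy^3\bmod\Fil^7$.
Change the weights of $(\xi,y,z)$ to $(4,3,6)$. A monomial of old weight $\geqq7$
other than $zy^2$ and $y^4$ has new weight $>12$. Hence, for $t=w-\lambda y$, the
leading form of $f$ is
$$\xi^3+\bar\ep z^2+\alpha zy^2+(\beta+\bar\lambda)y^4,$$
with $\alpha,\beta$ independent of $\lambda$. This is of type $E_6$ for at least one
of $\lambda=0,1$.

3. Set $\zeta=z+y^2$. Since $2\in\n$, we have
$$F=\zeta^2+\ep x^3+wy^4+\alpha xy^3+\beta y^5+H,$$
where $H$ is a $P$-linear combination of the other monomials in $x,y,\zeta$ of
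weight $\geqq13$. These have weight $>18$ for the weights $(6,4,9)$ and weight
$>30$ for the weights $(10,6,15)$. Take $t=w-\lambda y$, where $\lambda\in\{0,1\}$
is such that $\beta+\lambda$ is a unit. Then $f$ is of type $E_7$ if $\alpha$ is a
unit, and of type $E_8$ otherwise.
\end{proof}

\begin{pr}\label{prsl}
Suppose given an identification $P/\n=k[[w]]$ with a field $k$.
Assume that, for some weights, the leading form $F_0\in k[[w]][x,y,z]$ of $F$ is
one of the following:

{\rm (I)} $F_0=(1+w)z^c-G(x^a,y^b)$, where $G\in k[X,Y]$ is an irreducible form of
degree $\delta$ prime to $XY$, and $(a,b,c)$ is as follows:
$$\begin{array}{ll}
\delta=1:&\min(a,b,c)=1,\text{ or }(n,2,2),\ (2,3,3),\ (2,3,4),\ (2,3,5),\\
\delta=2:&(1,1,n),\ (1,n,2),\ (1,2,3),\\
\delta=3:&(1,1,2).
\end{array}$$
Here $n\geqq2$.

{\rm (II)} $F_0=G(x,y,(1+w)z^c)$, where $c\geqq1$ and $G$ is an anisotropic
quadratic form over $k$.

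\noindent
Then $F$ has a good slice.
\end{pr}

\begin{proof}
Let $d$ be the weight of $F_0$. The slice by $t=w$ has leading form $F_0|_{w=0}$.
If all three weights are $\leqq d/2$, we have $\Fil^{d+1}\subset\n^3$.
For a finite extension $k'$ of $k$, there is an enlargement with $P'/\n P'=k'[[w]]$.
So we may absorb a constant coefficient of a power of a variable by rescaling
that variable.

Suppose $\delta=1$. We may assume $F_0=x^a+y^b+(1+w)z^c$.
If an exponent is $1$, the slice by $w$ lies outside $\m_S^2$.
In the other cases, the slice by $w$ has the type in the second column below,
except for the prime in the third column:
$$\begin{array}{c|c|l}
(n,2,2)&A&p=2:\text{ Lemma \ref{lmsl}.1 applies}\\
(2,3,3)&D&p=3:\text{ Lemma \ref{lmsl}.2 applies}\\
(2,3,4)&E_6&p=2:\text{ Lemma \ref{lmsl}.3 applies}\\
(2,3,5)&E_8&
\end{array}$$
The lemma is applied after permuting the variables.
For $\delta=2$ and $(a,b,c)=(1,n,2)$, we may assume
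$F\equiv x^2+(1+w)z^2\bmod\n^3$, and we argue as for $(n,2,2)$.

The remaining cases in (I) are $(1,1,n)$ and $(1,2,3)$ with $\delta=2$, and $(1,1,2)$
with $\delta=3$. If $G$ is separable, the slice by $w$ is of type $A$, $E_6$ and $D$
respectively. If $G$ is inseparable, then $p=\delta$ and $G=\gamma(X^p+sY^p)$ with
$s\in k\setminus k^p$. Lift $\gamma$ and $s$ to $P$. Since $pb$ is a power of $p$,
$$P'=P[\sigma]/\bigl(\sigma^{pb}-s(1+w)^{-1}\bigr)$$
is an enlargement, and $sy^{pb}=(1+w)(\sigma y)^{pb}$ in $P'$.
We replace $y$ by $\sigma y$ and $F$ by $-F/\gamma$. Then parts 1, 3 and 2 of
Lemma \ref{lmsl} apply respectively.

In case (II), we have $F\equiv G(x,y,0)\bmod(z\n+\n^3)$, and $G(x,y,0)$ is
irreducible over $k$. The argument for $(1,1,n)$ applies without change.
\end{proof}

\section{A hypersurface from divisor classes}\label{scl}

We attach an equation as in Proposition \ref{prsl} to a log terminal singularity.

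Let $R$ be an excellent normal local domain of dimension $2$ with residue field $k$.
By \cite{Li2}, there is a resolution $Z\to{\rm Spec}\,R$ whose exceptional curves
$E_j$ form a divisor with simple normal crossings. We call it a log resolution.
Degrees and intersection numbers are taken over $k$.
The matrix $(E_i\cdot E_j)$ is negative definite. Consequently, an exceptional
$\QQ$-divisor is effective if its intersection number with each of its
components is $\leqq0$.

\begin{df}\label{dflt}
Define $a_j\in\QQ$ by the equations $(K_Z+\sum_j(1-a_j)E_j)\cdot E_i=0$, where
$K_Z\cdot E_i$ is given by the adjunction formula.
The ring $R$ is {\em log terminal} if $a_j>0$ for all $j$.
\end{df}

This is the usual klt condition. It is independent of $Z$, and is preserved by
henselization and completion. We need the following three results.

\begin{thm}\label{thmKo}
{\rm 1. (\cite[Proposition 2.28]{Ko})}
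A log terminal surface singularity is rational. In particular, the exceptional
divisor of a log resolution contains no loop.

{\rm 2. (\cite[Theorem 10.4]{Ko})}
Let $L$ be a divisor on a resolution $Z$, numerically equivalent to
$K_Z+N+\sum d_jE_j$, where $N$ is a $\QQ$-divisor, $N\cdot E_j\geqq0$ and
$0\leqq d_j<1$ for all $j$. Then $H^1(Z,{\cal O}_Z(L))=0$.

{\rm 3. (\cite[Lemma 10.6]{Ko})}
Let $E$ be a regular proper curve with $H^0(E,{\cal O}_E)=k$ and $\deg K_E<0$.
Then $H^1(E,{\cal O}_E)=0$, and $|-K_E|$ embeds $E$ as a conic in ${\mathbf P}^2_k$.
If $E$ has a divisor of odd degree, then $E\simeq{\mathbf P}^1_k$.
\end{thm}

In the rest of this section, $R$ is complete and log terminal, and $X={\rm Spec}\,R$.
Fix a log resolution $Z_0$ with at least one exceptional curve.
The letter $Z$ denotes $Z_0$ or any scheme obtained from it by blowing up closed
points. We identify an exceptional curve with its strict transforms.

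For an exceptional curve $E\subset Z_0$, set ${\rm Div}={\rm Div}(X)\oplus\ZZ E$,
where ${\rm Div}(X)$ is the group of Weil divisors. A rational function $h\neq0$
has a divisor $\dv\,h\in{\rm Div}$. For $D\in{\rm Div}$, set
$$H^0(D)=\{h\mid D+\dv\,h\geqq0\}\cup\{0\}.$$
Let $D^*$ be the $\QQ$-divisor on $Z$ obtained from the strict transform of $D$ by
adding multiples of the exceptional curves $E_j\neq E$ so that $D^*\cdot E_j=0$ for
all of them. It is compatible with pull-back and is effective if $D$ is effective.
Further, $(\dv\,h)^*$ is the divisor of $h$ on $Z$.
We write $(D\cdot E)=D^*\cdot E$. Then $(E\cdot E)=E^*\cdot E^*<0$.
For $D\in{\rm Div}(X)$, the $\QQ$-divisor $D|_E=D^*|_E$ on $E$ is independent of $Z$.

Let $K\in{\rm Div}$ be the image of a canonical divisor $K_Z$. Define $B_Z$ by
$$(K+E)^*=K_Z+E+B_Z.$$
It is supported on the exceptional curves other than $E$.

\begin{lm}\label{lmE}
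We can choose $E$ so that $((K+E)\cdot E)<0$ and, for every $Z$, all the coefficients
of $B_Z$ are $<1$.
\end{lm}

\begin{proof}
On $Z_0$, the divisors $\sum\alpha_jE_j$ having negative intersection with every $E_j$
form a non-empty open cone, and their coefficients are positive.
Choose a rational point of this cone such that $\alpha_j\leqq a_j$ for all $j$, with
equality for exactly one index. Let $E$ be the corresponding curve, and write
$\sum(1-a_j+\alpha_j)E_j=E+B'$. The coefficients of $B'$ are $<1$, and
$K_{Z_0}+E+B'$ has negative intersection with every $E_j$.
Hence $B'-B_{Z_0}$ has negative intersection with every $E_j\neq E$, and so it is
effective. This proves the assertion on $B_{Z_0}$, and gives
$((K+E)\cdot E)\leqq(K_{Z_0}+E+B')\cdot E<0$.

A closed point of $Z$ lies on at most two exceptional curves. The coefficient of the
new curve on its blow-up is the sum of their coefficients in $E+B_Z$, minus $1$.
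So the assertion for all $Z$ follows by induction.
\end{proof}

We fix such a curve $E$.

\begin{lm}\label{lmres}
{\rm 1.}
For $D\in{\rm Div}(X)$, restriction of functions gives an exact sequence
$$0\to H^0(D-E)\to H^0(D)\to H^0(E,\lfloor D|_E\rfloor)\to0.$$
In particular, we have $H^0(E,{\cal O}_E)=k$.

{\rm 2.}
There are integers $m_Q\geqq1$ for the closed points $Q\in E$, almost all equal to $1$,
such that the image of $D\mapsto D|_E$ is
$\Lambda=\bigoplus_Q\ZZ\cdot Q/m_Q$.
Restriction induces an isomorphism from ${\rm Div}$ modulo principal divisors to
$\Lambda$ modulo the principal divisors of $E$.

{\rm 3.}
The curve $E$ is a conic, and we have
\begin{equation}
\sum_Q(1-1/m_Q)\deg Q<2.\label{eqFano}
\end{equation}
\end{lm}

\begin{proof}
1. If $h\in H^0(D)$, then $D^*+(\dv\,h)^*\geqq0$. So the restriction map is defined,
and its kernel is $H^0(D-E)$. For the surjectivity, we may assume $(D\cdot E)\geqq0$,
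since otherwise the target is $0$.

Choose $Z$ on which the support of $D^*$ and the exceptional curves together have
simple normal crossings. Set $M=\lceil D^*-B_Z\rceil$ and $\Delta=B_Z|_E$.
The divisor $\Delta$ is independent of $Z$. We have
$$M-E=K_Z+\lceil(D-K-E)^*\rceil.$$
By Lemma \ref{lmE} and Theorem \ref{thmKo}.2, we have $H^1(Z,M-E)=0$.
Hence $H^0(Z,M)$ surjects onto $H^0(E,\lceil D|_E-\Delta\rceil)$.
We have $H^0(Z,M)\subset H^0(D)$. Also
$\lceil D|_E-\Delta\rceil\geqq\lfloor D|_E\rfloor$, since the coefficients of
$\Delta$ are $<1$. This proves the surjectivity, together with the equality
\begin{equation}
H^0(E,\lceil D|_E-\Delta\rceil)=H^0(E,\lfloor D|_E\rfloor)
\quad\text{if }(D\cdot E)\geqq0.\label{eqdiff}
\end{equation}
The case $D=0$ gives $H^0(E,{\cal O}_E)=k$.

2. Let $D$ be a prime divisor on $X$. Since $R$ is henselian, its strict transform in
$Z_0$ has a single closed point. Each connected component of
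$\bigcup_{E_j\neq E}E_j$ meets $E$ in exactly one point, by Theorem \ref{thmKo}.1.
The exceptional part of $D^*$ has positive coefficients on the component containing
this closed point, if there is one, and vanishes on the others.
Hence $D|_E$ is a positive multiple of a single point.

It follows that the image $\Lambda$ is a direct sum of subgroups of the groups
$\QQ\cdot Q$. It contains the principal divisors of $E$, since rational functions on
$E$ lift. Thus it contains every $Q$. The denominators are bounded, and they occur
only at the points where $E$ meets other exceptional curves of $Z_0$.
This gives the integers $m_Q$.

Every element of ${\rm Div}$ is linearly equivalent to an element of ${\rm Div}(X)$.
So the map on classes is defined and surjective. Suppose that $D\in{\rm Div}(X)$ and
that $D|_E+\dv\,\bar h=0$ for a rational function $\bar h$ on $E$.
By 1, $\bar h$ lifts to $h\in H^0(D)$. Then $D+\dv\,h\in{\rm Div}(X)$ is effective and
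restricts to $0$, so it is $0$. This proves the injectivity.

3. Take $D$ such that $D|_E$ is the sum of $\sum_Q(1-1/m_Q)Q$ and an integral divisor
of large degree. The two divisors in (\ref{eqdiff}) are then base point free and have
the same sections, so they are equal. This gives $\Delta\geqq\sum_Q(1-1/m_Q)Q$.
By adjunction, we have $\deg(K_E+\Delta)=((K+E)\cdot E)<0$.
The assertion follows from Theorem \ref{thmKo}.3.
\end{proof}

We choose three distinct closed points $Q_1,Q_2,Q_3\in E$, including all the points
with $m_Q>1$. Write $m_i=m_{Q_i}$ and $\delta=\deg Q_3/\deg Q_1$.
By (\ref{eqFano}), at most three points satisfy $m_Q>1$, and at most one of them is
not rational. We make the choice as follows.

(I) Suppose $E\simeq{\mathbf P}^1_k$. If all the points with $m_Q>1$ are rational, we take
three rational points, and $\delta=1$. Otherwise we take the non-rational one as $Q_3$,
and we take $Q_1,Q_2$ rational. The inequality (\ref{eqFano}) reads
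$$(1-1/m_1)+(1-1/m_2)+\delta(1-1/m_3)<2.$$
After reordering the rational points, $\delta$ and $(m_1,m_2,m_3)$ are as listed in
Proposition \ref{prsl} (I).

(II) Suppose that $E$ has no rational point. Then every closed point has even degree.
At most one point satisfies $m_Q>1$, and it has degree $2$.
The points of degree $2$ are the sections of the conic by lines.
We take $Q_1,Q_2,Q_3$ cut out by three linearly independent linear forms, with
$m_1=m_2=1$. Here $\delta=1$.

In both cases, the class of $Q_1$ generates ${\rm Pic}(E)\simeq\ZZ$.

\begin{pr}\label{prT}
There exist $P$ and $F$ as in Proposition {\rm\ref{prsl}} and a local morphism
$R\to P/(F)$, inducing an isomorphism of the residue fields, such that $x,y,z$ are
nilpotent in $P/(F)$ modulo $\m_R$.
\end{pr}

\begin{proof}
By Lemma \ref{lmres}.2, there are $D_i\in{\rm Div}(X)$ with $D_i|_E=Q_i/m_i$.
By lifting the function $1$ using Lemma \ref{lmres}.1, we may assume that the $D_i$ are
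effective. For $\alpha\in\ZZ^3$, set $D_\alpha=\sum\alpha_iD_i$.
By Lemma \ref{lmres}.2, the map $\alpha\mapsto D_\alpha$ is a surjection onto ${\rm Div}$
modulo principal divisors. Its kernel $N_0$ has the basis
$$\nu_1=(m_1,-m_2,0),\qquad\nu_2=(-\delta m_1,0,m_3).$$
Choose $\nu_3\in\ZZ^3$ and rational functions $\theta_1,\theta_2,\theta_3$ such that
$$D_{\nu_1}+\dv\,\theta_1=0,\qquad D_{\nu_2}+\dv\,\theta_2=0,\qquad
D_{\nu_3}+\dv\,\theta_3=E.$$
Since $(E\cdot E)\neq0$, the $\nu_i$ form a basis of a subgroup $N\subset\ZZ^3$ of finite
index.

We define the ring. Let $x_1,x_2,x_3$ be variables and consider the subring
$$C=\bigoplus_{\alpha\in\ZZ^3}\Gamma(X,{\cal O}_X(D_\alpha))\,x^\alpha$$
of the Laurent polynomial ring over the fraction field of $R$.
It contains the $x_i$, and the $\theta_ix^{\nu_i}$ are units of $C$.
Let $T$ be the quotient of $C\otimes_RR[[w]]$ by the relations
\begin{equation}
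\theta_1x^{\nu_1}=1,\qquad(1+w)\theta_2x^{\nu_2}=1,\qquad\theta_3x^{\nu_3}=1.\label{eqrel}
\end{equation}
For any system of representatives $\alpha$ of $\ZZ^3/N$, we have
$$T=\bigoplus_\alpha\Gamma(X,{\cal O}_X(D_\alpha))\,x^\alpha\otimes_RR[[w]].$$
In particular, $T$ is finite over $R[[w]]$.

Next, we filter $T$ by giving $hx^\alpha$ the weight
$${\rm ord}_E(h)-(D_\alpha\cdot E)/(E\cdot E)$$
and $w$ the weight $0$. We multiply all the weights by a common denominator to make them
integers. The $x_i$ have positive weight, and the units in (\ref{eqrel}) have weight $0$.
So the filtration is multiplicative and is compatible with the direct sum above.
On each of the finite $R$-modules $\Gamma(X,{\cal O}_X(D_\alpha))$, the filtration by
${\rm ord}_E$ defines the $\m_R$-adic topology, by Chevalley's lemma.
Hence the filtration defines the $\m_R$-adic topology on $T$, and $T$ is complete for it.

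We compute $\gr\,T$. Multiplication by $(\theta_3x^{\nu_3})^{-j}$ identifies
$H^0(D_\alpha-jE)x^\alpha$ with $H^0(D_\beta)x^\beta$, where $\beta=\alpha-j\nu_3$.
By Lemma \ref{lmres}.1, we obtain
$$\gr\,T=\bigoplus_{\beta\in\ZZ^3/N_0}
H^0(E,\lfloor D_\beta|_E\rfloor)\,x^\beta\otimes_kk[[w]].$$
The multiplication is governed by the first two relations in (\ref{eqrel}), with
$\theta_i$ replaced by $\bar\theta_i=\theta_i|_E$.
We have $\lfloor D_\beta|_E\rfloor=\sum\lfloor\beta_i/m_i\rfloor Q_i$. Set $U=x_1^{m_1}$ and
$$A=\bigoplus_{n\geqq0}H^0(E,nQ_1)\,U^n.$$
Then $\gr\,T$ is free over $A\otimes_kk[[w]]$, with the basis $x^\beta$ for
$0\leqq\beta_i<m_i$. The relations are
$$x_1^{m_1}=U,\qquad x_2^{m_2}=V,\qquad(1+w)x_3^{m_3}=W,$$
where $V=\bar\theta_1U$ and $W=\bar\theta_2^{-1}U^\delta$.
The sections $U,V,W\in A$ have the zero divisors $Q_1,Q_2,Q_3$.

In case (I), we have $A=k[U,V]$, and $W=G(U,V)$ is an irreducible form of degree $\delta$
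prime to $UV$. In case (II), we have $A=k[U,V,W]/(G)$ for an anisotropic quadratic form $G$.
Writing $x,y,z$ for $x_1,x_2,x_3$, we obtain
$$\gr\,T=k[[w]][x,y,z]/(F_0)$$
with $F_0$ as in Proposition \ref{prsl}.

Finally, we lift this presentation. By the completeness, $\Fil^eT$ is generated by the
monomials in $x,y,z$ of weight $\geqq e$, and $T$ is a complete local ring with
$T/(x,y,z)=k[[w]]$. By the Cohen structure theorem, there is a surjection
${\cal O}[[x,y,z,w]]\to T$, where ${\cal O}$ is a field if $p=0$ and a Cohen ring if $p>0$.
If $p=0$, let $P$ be this power series ring. If $p>0$, the kernel contains an element $p-g$
with $g\in(x,y,z)$, and we set $P={\cal O}[[x,y,z,w]]/(p-g)$.

In both cases, $P$ is regular with parameters $x,y,z,w$, and $p\in\n$.
The surjection $P/\n\to k[[w]]$ of discrete valuation rings is an isomorphism.
Since $\Fil^eP\to\Fil^eT$ is surjective for every $e$, the kernel of $P\to T$ contains an
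element $F$ with leading form $F_0$. The morphism $P/(F)\to T$ induces an isomorphism of the
graded rings, so it is an isomorphism. The elements $x,y,z$ are nilpotent modulo $\m_R$,
since the filtration defines the $\m_R$-adic topology.
\end{proof}

\section{Existence of regular covers}\label{smain}

We combine the constructions of the preceding sections.
The passage from complete rings to henselian rings uses two approximation theorems.

\begin{thm}\label{thmapp}
Let $R$ be an excellent henselian local ring with completion $\hat R$.

{\rm 1. (\cite[Th\'eor\`eme 3]{El})}
A finite $\hat R$-module which is locally free on the punctured spectrum is isomorphic to
the completion of a finite $R$-module.

{\rm 2. (\cite{Po})}
For every $n$, a solution in $\hat R$ of a finite system of polynomial equations over $R$
is congruent modulo $\m_R^n\hat R$ to a solution in $R$.
\end{thm}

\begin{thm}\label{thmmain}
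Let $R$ be an excellent henselian normal local domain of dimension $2$.
If $R$ is log terminal, there exists a regular local ring which contains $R$ and is finite
over $R$.
\end{thm}

\begin{proof}
First, assume that $R$ is complete. Take $R\to P/(F)$ as in Proposition \ref{prT}.
By Proposition \ref{prsl}, $F$ has a good slice $f\in S=P'/(t)$.
The maximal ideal of $S/(f)$ is generated by $x,y,z$, which are nilpotent modulo $\m_R$.
Its residue field is finite over that of $R$. Hence $S/(f)$ is a cover of $R$.
If $f\notin\m_S^2$, this cover is regular. Otherwise, $S/(f)$ has a regular cover by
Propositions \ref{prA}, \ref{prD}, \ref{prE6}, \ref{prE7} and \ref{prE8}.
The composition is a regular cover of $R$, and it is injective since $R$ is a domain.

In general, $\hat R$ is normal and log terminal. Let $B$ be a regular cover of $\hat R$.
It is a reflexive $\hat R$-module, so it is locally free on the punctured spectrum.
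By Theorem \ref{thmapp}.1, we have $B\simeq M\otimes_R\hat R$ for a finite $R$-module $M$.
Fix a finite presentation of $M$. A structure of commutative unital algebra on $M$ is given
by structure constants and a unit element. With auxiliary variables for the relations of
$M$, the axioms form a finite system of polynomial equations over $R$.
The ring $B$ gives a solution in $\hat R$.

By Theorem \ref{thmapp}.2, $M$ has an $R$-algebra structure such that
$M/\m_R^2M\simeq B/\m_R^2B$ as rings. Then $M$ is local of embedding dimension $2$.
Since its completion is isomorphic to $B$ as a module, $M$ is a faithful $R$-module and
has dimension $2$. Thus $M$ is a regular cover of $R$.
\end{proof}

Rational double points are log terminal. So the theorem includes Artin's existence theorem
and extends it to every mixed characteristic.

\begin{cor}\label{corcodim}
Let $X$ be an excellent normal scheme, and let $x\in X$ be a point of codimension $2$ such
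that ${\cal O}_{X,x}$ is log terminal. Then there exist an \'etale neighborhood $U$ of $x$
and a finite surjection $V\to U$ from a regular scheme.
\end{cor}

\begin{proof}
The henselization of ${\cal O}_{X,x}$ is excellent and log terminal.
Its regular cover descends to a finite dominant morphism $V\to U$ over a connected \'etale
neighborhood $(U,x')$ of $x$. By faithful flatness, $V$ is regular above $x'$.
The non-regular locus of $V$ is closed by excellence, and it suffices to remove its image
from $U$.
\end{proof}

For complete rings with algebraically closed residue field, the finiteness in the next
corollary is the theorem of Carvajal-Rojas and Yasuda \cite{CY}.

\begin{cor}\label{corpi}
Let $R$ be as in Theorem {\rm\ref{thmmain}}, log terminal with separably closed residue
field. Then the \'etale fundamental group of the punctured spectrum of $R$ is finite,
of order at most the degree of any regular cover.
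\end{cor}

\begin{proof}
A regular cover $B$ is strictly henselian. By the purity of the branch locus, its punctured
spectrum is simply connected. Hence the function field of every connected finite \'etale
cover of the punctured spectrum of $R$ embeds in the fraction field of $B$ over that of $R$.
\end{proof}

\noindent{\it Example.}
1. The theorem does not extend to log canonical singularities.
The completed cone over a smooth plane cubic over an algebraically closed field has infinite
local fundamental group. By the proof of Corollary \ref{corpi}, it has no regular cover.

2. The theorem does not extend to dimension $3$. If a normal local domain has a finite
regular extension, its divisor class group is torsion, as one sees by taking norms.
The terminal singularity $k[[x,y,z,w]]/(xy-zw)$ has class group $\ZZ$.

\end{document}
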